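# Finite-time blow-up for the 2D Boussinesq system with vertical viscosity and a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two-dimensional Boussinesq system with vertical viscosity and no thermal diffusion is not globally regular under smooth forcing. The fluid starts at rest and there is no heat source. The body force is compactly supported and $C^\infty$ in space and time, up to and including the singular time. The proof uses the maximal smoothing effect of vertical viscosity to select, one at a time, the waves of a chain of echoes.

## 1. Introduction

Consider, for $(x,y)\in\mathbb R^2$,

$$
\partial_tu+u\cdot\nabla u+\nabla\Pi=\partial_y^2u+\theta e_2+f,\qquad \partial_t\theta+u\cdot\nabla\theta=0,\qquad \operatorname{div}u=0. \tag{1}
$$

**Previous results.** The unforced Boussinesq system is globally regular in the following cases:

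- full viscosity or full thermal diffusion (Chae [4], Hou–Li [9]);
- horizontal viscosity alone or horizontal diffusion alone (Danchin–Paicu [8]; see also [11]);
- vertical viscosity together with vertical diffusion (Cao–Wu [3], Li–Titi [12]).

Vertical viscosity alone is not covered. See [1] for partial results on the remaining partially dissipative systems. To my knowledge, global regularity for (1) has been open both with and without a force.

The blow-up theorems I know concern the inviscid system. Chen and Hou [5] obtained blow-up from smooth data at a boundary. Córdoba, Laín-Sanclemente and Martínez-Zoroa [6] obtained it in the plane with $C^{1,\alpha}$ forces. Alpöge and Buckmaster [2] obtained it with $C^\infty$ forces in both equations.

**Theorem.** *Let $T>0$, and let $\theta_0\in C_c^\infty(\mathbb R^2)$ equal $y$ near the origin. There are a force $f\in C_c^\infty([0,T]\times\mathbb R^2)$ and a smooth solution $(u,\theta,\Pi)$ of (1) on $[0,T)$, supported in a fixed disc, with $u(0)=0$ and $\theta(0)=\theta_0$, such that*

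$$
\lim_{t\uparrow T}(T-t)^B\|\nabla\theta(t)\|_\infty=\infty\ \text{ for every }B,\qquad \int_0^T\|\operatorname{curl}u\|_\infty\,dt=\infty .
$$

*Moreover $\partial_yu$ and $\partial_y^2u$ stay bounded, and $u,\theta$ stay bounded in $C^s$ for every $s<1$.*

The $L^2$ estimate for differences shows that solutions in $C([0,T'];H^3)$ are unique. So these data and this force admit no global $H^3$ solution, and the regularity problem for (1) with smooth forces has a negative answer. The proof uses the force essentially, and **the case $f=0$ is not decided here**.

Since $(\Delta u_1,0)-\partial_y^2u=\nabla\partial_xu_1$, the theorem also holds with the viscous term $(\Delta u_1,0)$. By compact support, it also holds on tori and in domains that contain the disc.

**Method.** Jiu, Yu and Zheng [10] proved regularity for an axisymmetric MHD system with only vertical viscosity. Their key idea is that this viscosity gains two vertical derivatives without requiring any horizontal regularity of the forcing. They combine this gain with estimates that lose arbitrarily little regularity.

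A similar gain appears in our construction of a singularity. By maximal vertical smoothing (Lemma 1), a temperature wave with vertical frequency $\kappa$ drives a velocity smaller by a factor $1+\kappa^2$, up to an arbitrarily small power loss. Thus a wave is active only while its crests are vertical, and a tiny shear switches it on or off. An active wave acting on an inactive layer with large $\partial_y\theta$ creates a larger, inactive wave. We switch that wave on and repeat. In this way a seed smaller than any prescribed power of its frequency grows into a new, steeper layer.

Cascades of layers with errors placed in the force are due to Córdoba and Martínez-Zoroa [7]; see also [2, 6]. Echo chains for the fully viscous Boussinesq system near Couette flow appear in [13, 14]. We also use Nash's device of smoothing between steps and the Davies–Gaffney weighted energy estimate.

## 2. The construction

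### 2.1. A sheared frame

Write $\nabla^\perp=(-\partial_y,\partial_x)$ and $\{a,b\}=a_xb_y-a_yb_x$. Near the origin we seek

$$u=(\sigma'(t)y,0)+\nabla^\perp\psi,\qquad\theta=y+\rho .$$

Put $X=x-\sigma(t)y$ and $Y=y$. The bracket keeps its form, $\partial_y$ becomes $D=\partial_Y-\sigma\partial_X$, and $\Delta$ becomes $\Delta_\sigma=\partial_X^2+D^2$. For $U=(\psi,\rho)$ define $E=(E_1,E_2)$ by

$$
E_1(U)=(\partial_t-D^2)\Delta_\sigma\psi-\partial_X\rho+\{\psi,\Delta_\sigma\psi\},\qquad E_2(U)=\partial_t\rho+\partial_X\psi+\{\psi,\rho\}.
$$

The vorticity form of (1) is then $E_1-\sigma''=\operatorname{curl}f$ and $E_2=0$.

### 2.2. Scales and strips

Set $N_n=2^{2^n}$, $d_n=e^{-n^3}$, $\delta_n=e^{-n^4}$, and

$$
t_n=T-4\sum_{i\ge n}d_i^2,\quad s_n=-\sum_{i\ge n}\delta_i,\quad p_n=(X_n,Y_n)=\sum_{i\ge n}(s_id_i,-d_i).
$$

Let $z_n=X-X_n+s_n(Y-Y_n)$. Then $z_n(p_{n+1})=0$ and

$$z_{n-1}=z_n-\delta_{n-1}(Y-Y_n).\tag{2}$$

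Fix a large absolute constant $k_0$, and put $J(k)=2^{k^{15}}$. Given integers $(k_n)_{n\ge n_0}$, define

$$
\Theta_n=N_n^{k_n^{-2}},\qquad G_n=N_n^{k_n^{-5}},\qquad\Lambda_n=N_n^{k_n^{-13}},\qquad a_n=\frac{G_{n+1}}{\delta_nN_n}.
$$

Call the sequence *admissible* if

$$k_0\le k_n\le k_{n+1}\le k_n+1,\qquad k_n\to\infty,\qquad n\ge J(k_n)^5,\qquad\Lambda_n\ge e^{n^5}.$$

Then $\Theta_n\le\Theta_{n+1}^{2/3}$, $\Lambda_n\le\Lambda_{n+1}^{2/3}$ and $G_{n+1}\le G_n^2$. We always take $n_0$ large, so that $t_{n_0}>0$.

The $n$th layer will be supported in the strip

$$S_n=\{|z_n|\le2/\Lambda_n,\ |Y-Y_n|\le e^{n^2}d_n\}.$$

For $i\ge n+2$ we have $z_n(p_i)=\sum_{n<h<i}(s_n-s_h)d_h\le-\delta_nd_{n+1}$. On $S_i$,

$$|z_n-z_n(p_i)|\le2/\Lambda_i+2\delta_ne^{i^2}d_i\le\delta_nd_{n+1}/2 .$$

Hence only consecutive strips can meet:

$$\operatorname{dist}(S_n,S_i)\ge1/\Lambda_n\qquad(|i-n|\ge2).\tag{3}$$

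### 2.3. The shear

Fix $n$. Drop the index from $N,k,\Theta,G,\Lambda,d,z$, and put

$$M=N_{n-1}=\sqrt N,\qquad K=\delta_{n-1}M,\qquad m=k^7,\qquad J=J(k).$$

A *mode* is a pair $\mu=(j,l)\in\mathbb Z^2$ with $|j|\le J$ and $|l|\le J^2$. Its phase is $\varphi_\mu=jNz_n+lMz_{n-1}$. For $\mu\ne0$, its horizontal and vertical frequencies are

$$
\xi_\mu=jN+lM,\qquad\kappa_\mu=D\varphi_\mu=\xi_\mu(s^\mu-\sigma),\qquad\text{where } s^\mu=s_n-lK/\xi_\mu .
$$

Put $\kappa_0=0$. If $j\ne0$, then $|\xi_\mu|\ge N/2$ and $|s^\mu-s_n|\le N^{-1/3}/2$. If $j=0$, then $s^\mu=s_{n-1}$.

On $[0,1]$ let $H(t)=e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$, extended by $0$ and $1$. For $r\ge1$ and $0<\varepsilon<1$,

$$|H^{(r)}|\le C_{r,\varepsilon}\min(H,1-H)^{1-\varepsilon}.\tag{4}$$

A *step* from $a$ to $b$ of duration $\tau$ is a time translate of $a+(b-a)H(t/\tau)$. A *fast move* from $a$ to $b$ is a monotone succession of steps of duration $G^{-2}$. Its intermediate stops are exactly the values $s^\mu$ strictly between $a$ and $b$.

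Let $\mu_q=(1,m-q)$. Starting from $\sigma(t_n)=s_n$, define $\sigma$ on $[t_n,t_{n+1}]$ as follows.

1. For $q=0,\dots,m$, make a fast move to $s^{\mu_q}$ and rest there during an interval $I_q$. Take $|I_q|=\Lambda^{-2}$ for $q<m$, and $|I_m|=d^2$.
2. Make a last fast move to $s_n+N^{-1/3}$.
3. Make one step of duration $d^2$ to $s_{n+1}$, and rest until $t_{n+1}$.

The final rest lasts at least $d^2$. Put $\sigma=s_{n_0}$ before $t_{n_0}$, and $\sigma(T)=0$.

Write $\sigma=\bar\sigma+\sum_n\varsigma_n$, where $\bar\sigma$ moves only in part 3, by a step from $s_n$ to $s_{n+1}$. Each derivative of $\bar\sigma$ is bounded independently of the admissible sequence and tends to zero at $T$. The function $\varsigma_n$ is supported in $[t_n,t_{n+1}]$, and

$$|\varsigma_n^{(r)}|\le C_rN_n^{-1/3}G_n^{2r},\tag{5}$$

where $C_r$ depends only on $r$. Since $k_n\to\infty$, we get $\sigma\in C^\infty[0,T]$.

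On $I_q$ one computes

$$\kappa_{(j,l)}=\frac{KN\,(j(m-q)-l)}{N+(m-q)M}.$$

Consequently, for $\mu\neq0$,

$$
|\kappa_\mu|\ge K/2\quad\begin{cases}\text{on }I_q,\text{ unless }l=j(m-q)\text{, in which case }\kappa_\mu=0;\\ \text{at all times after the last fast move;}\\ \text{on all of }[t_n,T]\text{ if }j=0.\end{cases}\tag{6}
$$

### 2.4. The inductive step

Put $\Sigma_n=[t_{n+1}-d_n^2,T]\times\{|Y-Y_{n+1}|\le d_n/2\}$. A smooth real pair $U_n$ has **property $(\mathrm P_n)$** if on $\Sigma_n$

$$U_n=\sum_{|l|\le J(k_n)}(Q_l,P_l)e^{ilN_nz_n},$$

where the amplitudes satisfy three conditions.

- They vanish for $|z_n|>2/\Lambda_n$, and those with indices $\pm l$ are conjugate.
- For $r+|\alpha|\le k_{n+1}^{16}$, with $\partial^\alpha$ a spatial derivative and $\lambda_{r,\alpha}=(\Theta_{n+1}^r\Lambda_{n+1}^{|\alpha|})^{2/3}$,
$$|\partial_t^r\partial^\alpha P_l|\le a_n\Lambda_{n+1}^{1/12}\lambda_{r,\alpha},\qquad|\partial_t^r\partial^\alpha Q_l|\le\Theta_{n+1}^5N_n^{-4}\lambda_{r,\alpha}.$$
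- There is a constant $c\in\mathbb C$ with $\frac12\le|c|\le2$ such that $|P_{-1}(t,p_{n+1})-ca_n|\le a_n/\Lambda_{n+1}$.

**Proposition.** *There are an absolute constant $C_0$ and numbers $n_*(k)$ with the following property. Suppose the sequence is admissible, $n>n_0$, $n\ge n_*(k_n)$, and $U_{n-1}$ has property $(\mathrm P_{n-1})$. Then there is a smooth real $U_n=(\psi_n,\rho_n)$ on $[0,T]\times\mathbb R^2$, supported in $[t_n,T]\times S_n$, which has property $(\mathrm P_n)$ and satisfies (a)–(c).*

**(a)** *The pair $(f_n,h_n)=E(U_{n-1}+U_n)-E(U_{n-1})$ obeys the space-time bounds*
$$\|f_n\|_{C^k}\le N^{-1/2},\qquad\|h_n\|_{C^k}\le N^{2k-k^2}.$$

**(b)** *Up to a factor $\Theta^{C_0}$ on the right:*

- *$|\partial^i\psi_n|\le N^{i-2}$ and $|\partial^i\rho_n|\le N^{i-1}$ for space-time derivatives of order $i\le2k$;*
- *$|D\nabla\psi_n|+|D^2\nabla\psi_n|\le N^{-1}$;*
- *$|\nabla^2\psi_n|\le N^{-1}$ for $t\ge t_{n+1}$;*
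- *$|\partial_z\partial_Y\psi_n|+|\partial_Y^2\psi_n|\le N^{-1/2}$ in the coordinates $(z_n,Y)$.*

**(c)** *For $t\ge t_{n+1}$, the oscillation of $\rho_n$ on the horizontal segment of length $2\pi/N$ starting at $p_{n+1}$ is at least $3a_n$.*

## 3. Proof of the Proposition

### 3.1. Conventions and smoothing

Multiplicative constants may depend on $k$ and on the number of derivatives. They do not depend on $n$, on the sequence, or on $U_{n-1}$. We take $n$ large in terms of $k$, and $o(1)$ refers to $n\to\infty$ with $k$ fixed. Note that

$$G^m=N^{k^2},\qquad\Lambda^m=G^{1/k},$$

and that every fixed power of $1/d_n$ or $1/\delta_n$ is $o(\Lambda)$.

For a positive function $w(t)$, write $F=\mathcal O(w)$ if

$$|\partial_t^r\partial^\alpha F|\le C_{r,\alpha}\Theta^r\Lambda^{|\alpha|}w(t)\quad\text{on }[t_n,T],\text{ for all }r,\alpha.$$

Write $F\preceq w$ if $F=\mathcal O(\Theta^Cw)$ with an **absolute** exponent $C$. Since $k\ge k_0$, each such factor $\Theta^C$ is at most $N^{1/100}$. For a sum $\sum F_\mu e^{i\varphi_\mu}$, both notations refer to the amplitudes $F_\mu$. The ordinary $O(\cdot)$ denotes a pointwise bound only.

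We make two replacements, which are undone in §3.6.

**The shear.** Delete from $\sigma$ all $\varsigma_i$ with $N_i>N^{k^2}$. By (5), this changes $\sigma$ by at most $N^{-k^2/4}$ in $C^{k+1}$. It preserves (6) and gives $|\sigma^{(r)}|\le C_rN^{2r/k^3}$ on $[t_n,T]$. We then have

$$|\partial_t^r\kappa_\mu|\le C_r\Theta^{r/2}(1+|\kappa_\mu|).\tag{7}$$

Indeed, on a step from $a$ to $b$ in $[t_n,t_{n+1}]$, no $s^\mu$ lies strictly between $a$ and $b$. Thus $|\kappa_\mu|\ge|\xi_\mu||b-a|\min(H,1-H)$. Using (4) with $\varepsilon=k^{-5}$ gives the bound $C_rG^{2r+1}(1+|\kappa_\mu|)$. For $t\ge t_{n+1}$, use $|\sigma-s^\mu|\ge\delta_n/4$.

**The old layer.** Convolve its amplitudes $P_l,Q_l$ with a real smooth kernel at scale $1/\Theta$ in time (backwards) and $1/\Lambda$ in space. Choose the kernel with integral one and vanishing moments of orders $1,\dots,k^{16}$. On $[t_n,T]\times S_n$, Taylor's formula bounds the change in $C^{k+3}$ by

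$$C\Theta^{k+3}\Lambda^{-(k^{16}-k-3)/3}\le N^{-k^3/4}.$$

Put $\eta=\Lambda(Y-Y_n)$. Since $Ka_{n-1}=G$, the smoothed amplitudes satisfy there

$$
KP_l=\mathcal O(G\Lambda^{1/12}),\qquad Q_l\preceq M^{-4},\qquad KP_{-1}=G\big(c+O(\Lambda^{-1/4}\langle\eta\rangle)\big).\tag{8}
$$

The last estimate uses $K|\nabla P_{-1}|\le CG\Lambda^{3/4}$. By (2), within $S_n$ these amplitudes vanish unless

$$|Y-Y_n|\le Cd_*,\qquad d_*:=\frac1{\Lambda_{n-1}\delta_{n-1}}+\frac{\log N}{\Lambda}=o(d).\tag{9}$$

Denote the smoothed old layer by $(\psi^-,\rho^-)$.

### 3.2. Maximal vertical smoothing

Put $D_\mu=D+i\kappa_\mu$. Let $\beta(t)=G^2$ during the fast moves in $[t_n,t_{n+1}]$, and $\beta=1$ otherwise. Then $\int_{t_n}^T\beta\le C$ and $\beta\le\Theta$.

**Lemma 1.** *Let $\mu=(j,l)\ne0$, and let $w$ be nondecreasing with $N^{-C}\le w\le1$. Let $F_1,F_2=\mathcal O(\beta w)$ be smooth, zero for $t\le t_n$, and supported in a box $\{|z|\le b_1,\ |Y-Y_n|\le b_2\}\subset S_n$. There are smooth $v,\rho$, zero for $t\le t_n$, which solve*

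$$(\partial_t-D_\mu^2)v-\rho=F_1,\qquad\partial_t\rho+v=F_2\tag{10}$$

*up to errors that are $\mathcal O(N^{-B})$ for every $B$, and which satisfy*

$$v,\rho=\mathcal O(\Lambda^2w),\qquad(1+\kappa_\mu^2)v=\mathcal O(\Lambda^2\Theta^2w).$$

*They are supported in the box with $b_1$ increased by $CN^{-1/4}$, and with $b_2$ increased by $Cd\log N$ if $l=0$ and by $Cd_*$ if $l\ne0$.*

**Proof.** We first study the exact solution, writing $\kappa=\kappa_\mu$.

*Size.* Let $\zeta$ be the Fourier variable of $(X,Y)$, and put $\lambda=(\kappa+\zeta_2-\sigma\zeta_1)^2$. Then

$$\hat v'+\lambda\hat v=\hat\rho+\hat F_1,\qquad\hat\rho'+\hat v=\hat F_2.$$

We have $1+\kappa^2\le C\langle\zeta\rangle^2(1+\lambda)$. Together with (7), this gives

$$|\partial_t^r\lambda|\le C_r\big(\Theta\langle\zeta/\Lambda\rangle^2\big)^r(1+\lambda).\tag{11}$$

Say that a function of $(t,\zeta)$ has *size $w$* if its $r$th time derivative is bounded by $C_{r,b}\Theta^r\langle\zeta/\Lambda\rangle^{-b}w$ for all $r,b$. The $\hat F_i$ have size $\beta w$. We claim that $\hat v$ and $\hat\rho$ have size $w$.

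For $r=0$, use $|(\hat v,\hat\rho)|\le\int_{t_n}^t|(\hat F_1,\hat F_2)|$ and the monotonicity of $w$. For $r\ge1$, argue by induction. The second equation bounds $\partial_t^r\hat\rho$. To bound $\partial_t^r\hat v$, differentiate the first equation $r$ times and apply Duhamel's formula, (11), and

$$\int_{t_n}^te^{-\int_s^t\lambda}(1+\lambda(s))\,ds\le2 .$$

This proves the claim. It follows that $(1+\lambda)\hat v=\hat v+\hat\rho+\hat F_1-\hat v'$ has size $\Theta w$. By (7) and (11), $(1+\kappa^2)\hat v$ has size $\Lambda^2\Theta w$. Fourier inversion costs a factor $\Lambda^2$ and gives the stated bounds. By Plancherel they also hold in $L^2$.

*Support.* Call a function *negligible* on $I\times\Omega$ if each of its space-time derivatives is $O(N^{-B})$ in $L^\infty(I;L^2(\Omega))$ for every $B$. Let $\Omega$ be a half-plane bounded by a level line of $z$ or of $Y$, on which $F_1=F_2=0$. Suppose $(v,\rho)$ is negligible on $\Omega$ at the initial time of an interval $I$.

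(i) *Suppose $|\sigma-s_n|\le N^{-1/3}$ on $I$. Then $(v,\rho)$ is negligible on $I\times\Omega'$. Here $\Omega'\subset\Omega$ is obtained by moving the boundary by $N^{-1/4}$ in $z$, or by $|I|^{1/2}\log N$ in $Y$.*

Let $\Xi$ equal $0$ outside $\Omega$, equal $B\log N$ on $\Omega'$, and be affine in between. Since $Dz=s_n-\sigma$ and $DY=1$, we have $|I|\|D\Xi\|_\infty^2\le C_B$. The identity

$$\operatorname{Re}\int e^{2\Xi}\bar vD_\mu^2v=-\|D_\mu(e^\Xi v)\|_2^2+\|(D\Xi)e^\Xi v\|_2^2$$

gives

$$\frac d{dt}\|e^\Xi(v,\rho)\|_2^2\le(1+2\|D\Xi\|_\infty^2)\|e^\Xi(v,\rho)\|_2^2+\|(F_1,F_2)\|_2^2 .$$

Hence $\|(v,\rho)\|_{L^2(\Omega')}\le C_BN^{1-B}$. Interpolation with the global bounds handles spatial derivatives. The equations then handle time derivatives.

(ii) *Suppose $|\kappa|\ge K/2$ on $I$. Then $(v,\rho)$ is negligible on $I\times\Omega$.*

Suppose $v=\mathcal O(N^{-b})$ on $I$ in the $L^2(\Omega)$ sense, as is true for $b=-1$. Since $\partial_t\rho=-v$ on $\Omega$, the same holds for $\rho$. The identity

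$$\kappa^2v=\rho-\partial_tv+2i\kappa Dv+D^2v$$

then improves $b$ to $b+\frac14$. Iterating proves (ii).

If $l=0$, apply (i) until the end of the last fast move, and (ii) afterwards. If $l\ne0$, apply (i) before $I_m$ and during the last fast move. These two intervals have length at most $C\Lambda^{-2}$. By (6), (ii) applies on the other two intervals.

Thus the solution is negligible outside a box of the stated size. Multiply it by a cutoff that equals one on this box and has transition width $N^{-1/4}$. This makes only negligible changes. ∎

### 3.3. The amplitude equations

The unknown is a family $V=(v_\mu,\rho_\mu)$ with $V_{-\mu}=\overline{V_\mu}$ and $v_0=0$. It defines

$$
\psi=\sum_{\mu\ne0}\psi_\mu e^{i\varphi_\mu},\qquad\psi_\mu=\frac{v_\mu}{i\xi_\mu(1+\kappa_\mu^2/\xi_\mu^2)},\qquad\rho=\sum_\mu\rho_\mu e^{i\varphi_\mu}.
$$

Expand $E(\psi^-+\psi,\rho^-+\rho)-E(\psi^-,\rho^-)$ in modes by the product rule. Divide the $\mu$th amplitude of the first component by $i\xi_\mu$, and set aside its zero mode $E_{1,0}$. Keep all amplitudes of the second component. Call the resulting family $\mathcal E(V)$.

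Let $\mathcal LV$ be the left side of (10), with only the second equation for $\mu=0$. Define the coupling to the old layer by

$$(\mathcal CV)_{(j,l)}=iK\sum_{l'}l'P_{l'}v_{(j,l-l')}.$$

**Weights.** Let

$$g(Y)=\int_0^1(1-s)(4\pi s)^{-1/2}e^{-Y^2/4s}\,ds .$$

This function is positive, continuous and rapidly decreasing, with integral $\frac12$. Define $A\in\mathbb C$ and $A_q=A(G\Lambda^{-4})^q$ by

$$-A_m\,d^3\Lambda^{-1}(-ic/2)^m g(1)=a_n.\tag{12}$$

Put $W_q=|A|(G\Lambda^4)^q=\Lambda^{8q}|A_q|$. Let $W(t)=W_q$, where $q$ is the number of intervals among $I_0,\dots,I_m$ that have ended before $t$. Then

$$N^{-2k^2}\le|A|\le N^{-k^2},\qquad W\le G^2a_n\le\Theta/N.\tag{13}$$

Let $\vartheta_j=1$ for $|j|=1$, and $\vartheta_j=M^{-1/4}$ otherwise. Define the nondecreasing weights

$$
w_\mu(t)=\begin{cases}\vartheta_jW_{q+1}&\text{if }t\in I_q\text{ and }\kappa_\mu\ne0\text{ on }I_q,\\ \vartheta_jW(t)&\text{otherwise.}\end{cases}
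$$

Write $V\in\mathcal U(\gamma)$ if

$$v_\mu,\rho_\mu=\mathcal O(\gamma w_\mu),\qquad(1+\kappa_\mu^2)v_\mu=\mathcal O(\gamma\Theta^2w_\mu).$$

Write $F\in\mathcal S(\gamma)$ if $F_\mu=\mathcal O(\gamma\beta w_\mu)$. Up to negligible errors, Lemma 1 inverts $\mathcal L$ from $\mathcal S(\gamma)$ to $\mathcal U(\Lambda^2\gamma)$. For $\mu=0$ one simply integrates in time.

**Lemma 2.** *We have*

$$\mathcal E(V)=\mathcal LV-(0,\mathcal CV)+\mathcal R_1V+\mathcal R_2(V,V),$$

*with $\mathcal R_1$ linear and $\mathcal R_2$ bilinear. For $V\in\mathcal U(\gamma)$ and $V'\in\mathcal U(\gamma')$,*

$$\mathcal CV\in\mathcal S(\Lambda^{-3}\gamma),\qquad\mathcal R_1V\preceq\gamma W/M,\qquad\mathcal R_2(V,V')\preceq\gamma\gamma'W/M .$$

*In addition, $E_{1,0}\preceq(\gamma+\gamma^2)/N$.*

**Proof.** By homogeneity take $\gamma=\gamma'=1$.

*The coupling.* A term of $(\mathcal CV)_\mu$ is $\mathcal O(G\Lambda)$ times some $v_\nu$, where $\nu\ne\mu$ has the same $j$. There are three cases.

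- During a fast move, $w_\nu=w_\mu$ and $\beta\ge G\Lambda^4$.
- On $I_q$, if $\kappa_\nu=0$, then $\kappa_\mu\ne0$, so $w_\mu=G\Lambda^4w_\nu$.
- Otherwise (6) gives $v_\nu\preceq w_\mu/M^2$.

In each case the term is $\mathcal O(\Lambda^{-3}\beta w_\mu)$.

*Basic bounds.* Recall that $W\preceq1/N$, $P_l\preceq1/M$ and $|\kappa_\mu|\le|\xi_\mu|$. Also $|\xi_\mu|$ is comparable to $N$ if $j\ne0$, and to $M$ if $j=0\neq l$. The amplitudes of $\omega=\Delta_\sigma\psi$ are

$$\omega_\mu=i\xi_\mu v_\mu+2i(\xi_\mu\partial_X+\kappa_\mu D)\psi_\mu+\Delta_\sigma\psi_\mu=:i\xi_\mu(v_\mu+\tilde v_\mu).$$

The smoothing bound $(1+\kappa_\mu^2)v_\mu\preceq W$ gives $(1+\kappa_\mu^2)\tilde v_\mu\preceq W/M$. Using (6) for $j=0$, it also gives

$$\psi,\ D\psi\preceq W/N,\qquad\nabla\psi\preceq W,\qquad D\omega\preceq NW,\qquad\partial_X\omega\preceq N^2W.\tag{14}$$

*The first equation.* The linear remainder is $(\partial_t-D_\mu^2)\tilde v_\mu\preceq W/M$. Next,

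$$\{\psi,\omega\}=\partial_X\psi\,D\omega-D\psi\,\partial_X\omega\preceq NW^2\preceq W,\qquad\{\psi,\Delta_\sigma\psi^-\}\preceq W/M .$$

Division by $\xi_\mu$ gains at least a factor $M$.

The term $\{\psi^-,\omega\}$ preserves $j$, and $\nabla\psi^-\preceq M^{-3}$. For $j\ne0$ it is $\preceq M^{-3}N^2W=MW$, and it is divided by $|\xi_\mu|\ge N/2$. For $j=0$ it is already $\preceq W/M$.

These bounds, together with $\partial_X\rho_0\preceq W$, also give the estimate for $E_{1,0}$.

*The second equation.* The amplitudes of $\partial_X\psi$ differ from $v_\mu$ by terms $\preceq W/M$. In the coordinates $(z,Y)$ we have $\partial_z\varphi_\mu=\xi_\mu$ and $\partial_Y\varphi_\mu=-lK$. A bracket therefore costs a factor $\preceq NM$, and

$$\{\psi,\rho\}\preceq MW^2\preceq W/M,\qquad\{\psi^-,\rho\}\preceq NM^{-3}W=W/M .$$

It remains to compare $\{\psi,\rho^-\}$ with $-\mathcal CV$. For $j=0$, both are $\preceq W/M$ by (6). For $j\ne0$, the terms in which a derivative falls on an amplitude are $\preceq W/M$. Since $\{\varphi_\mu,Mz_{n-1}\}=-jNK$, the remaining terms are

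$$l'jNK\psi_\mu P_{l'}=-iKl'P_{l'}v_\mu\,\frac{jN}{\xi_\mu(1+\kappa_\mu^2/\xi_\mu^2)}.$$

Replacing the last fraction by $1$ makes an error $\preceq W/M$, because $jN/\xi_\mu=1+O(1/M)$ and $\kappa_\mu^2v_\mu\preceq W$. ∎

### 3.4. Solving the amplitude equations

Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi(0)=\int\chi=1$. The *seed* $F^0\in\mathcal S(1)$ has second component

$$A\,\chi(\Lambda z)\chi(\eta)\,\frac d{dt}H\big(G^2(t-t_n)\big)$$

in mode $\mu_0$, and its conjugate in mode $-\mu_0$. All its other entries vanish.

Given $F^i\in\mathcal S(\Lambda^{-i})$, use Lemma 1 to solve $\mathcal LV^i=F^i$ up to negligible errors, with $V^i\in\mathcal U(\Lambda^{2-i})$. Put

$$F^{i+1}=F^0-\mathcal E(V^0+\dots+V^i).$$

Apart from negligible errors, $F^{i+1}$ consists of $\mathcal CV^i$, $\mathcal R_1V^i$, and bilinear terms containing $V^i$. Since $w_\mu\ge M^{-1/4}W$, Lemma 2 gives $F^{i+1}\in\mathcal S(\Lambda^{-i-1})$.

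Stop at $i=k^{15}$. The modes of $F^i$ satisfy $|j|\le2^i$ and $|l|\le2^iJ$, so they stay in the prescribed set. The sum $V=\sum_{i<k^{15}}V^i$ satisfies

$$V\in\mathcal U(\Lambda^2),\qquad\mathcal E(V)=F^0+\mathcal O(N^{-k^2}).\tag{15}$$

Let $U_n$ be the pair defined by $V$.

By induction and Lemma 1, all supports lie in

$$\{|z|\le\Lambda^{-1}+CN^{-1/4},\ |Y-Y_n|\le Cd\log N\}\subset S_n .$$

Apart from the seed, every source term with $l\ne0$ contains either an amplitude with $l\ne0$ or an old amplitude. So (9) and the same induction give

$$V_{(j,l)}=0\quad\text{for }l\ne0,\ |Y-Y_n|>Cd_* .\tag{16}$$

### 3.5. The echo chain

We now compute $\rho_{(1,0)}$. By (15), Lemma 2 and (6),

$$\mathcal LV=(0,\mathcal CV)+F^0+O(M^{-1/2}W),\qquad|v_\mu|\le W/M\ \text{ whenever }|\kappa_\mu|\ge K/2.\tag{17}$$

Use the coordinates $(z,Y)$. Let $A_qr_q$ be the value of $\rho_{\mu_q}$ at the start of $I_q$. Put $\epsilon=G^{-1/2}$, and note that $\Lambda^{20m}\epsilon=o(1)$.

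**Fast moves.** The move preceding $I_q$ lasts at most $CG^{-2}$. Apart from the seed, it changes each $\rho_\mu$ by $O(\Lambda^3W_q/G)$. In particular,

$$r_0=\chi(\Lambda z)\chi(\eta)+O(\epsilon).$$

At the start of this move, $|v_{\mu_q}|\le W_q/M$. The propagator of $\partial_t-D_\mu^2$ is a contraction on $L^\infty$, by the maximum principle for $|v|^2$. Hence $|v_{\mu_q}|\le W_q/G$ at the start of $I_q$.

**Rests.** On $I_q$ we have $D_{\mu_q}=\partial_Y+(s_n-\sigma)\partial_z$, with $|s_n-\sigma|\le N^{-1/3}$. Every velocity amplitude in $(\mathcal CV)_{\mu_q}$ has $|\kappa|\ge K/2$. Thus $(v_{\mu_q},\rho_{\mu_q})$ solves

$$v_t=v_{YY}+\rho,\qquad\rho_t=-v$$

up to errors $O(W_q/G)$. Measure $t$ from the start of $I_q$. Duhamel's formula and Gronwall's inequality in $L^\infty$ give

$$
v_{\mu_q}=A_q\int_0^tb\big(s(t-s)\big)e^{s\partial_Y^2}r_q\,ds+O(W_q/G),\qquad b(x)=\sum_{i\ge0}\frac{(-x)^i}{(i!)^2}.
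$$

To check the explicit term, note that at frequency $\zeta$ its multiplier has Laplace transform $(p^2+\zeta^2p+1)^{-1}$.

Write $|I_q|=h^2$ and $g_h=h^{-1}g(\cdot/h)$. With convolution in $Y$,

$$\int_{I_q}v_{\mu_q}\,dt=A_qh^4\big(g_h*r_q+O(h^4)\,g_h*|r_q|\big)+O(W_q/G).\tag{18}$$

Similarly, $\int_{I_q}|v_{\mu_q}|\,dt\le2|A_q|h^4g_h*|r_q|+O(W_q/G)$.

**One echo.** Let $q<m$, so that $h=1/\Lambda$. At the start of $I_q$ we have $\rho_{\mu_{q+1}}=O(\Lambda^2W_q)$, by continuity from the left. On $I_q$, (17) gives

$$\partial_t\rho_{\mu_{q+1}}=-iKP_{-1}v_{\mu_q}+O(W_q).$$

Combining this with (8), (18) and the next fast move, we obtain on $S_n$

$$r_{q+1}=-ic\,g_h*r_q+O\big(\Lambda^{-1/4}\langle\eta\rangle\,g_h*|r_q|\big)+O(\epsilon).$$

In the variable $\eta$, the operator $g_h*$ is convolution with $g$, which preserves polynomial decay. On $S_n$ we have $\langle\eta\rangle\le\Lambda$. Induction therefore gives, uniformly,

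$$r_q=(-ic)^q\chi(\Lambda z)\,(g^{*q}*\chi)(\eta)+o(1)\langle\eta\rangle^{-(m+2-q)},\qquad0\le q\le m.\tag{19}$$

Formula (19) also holds outside $S_n$. There $r_q=0$, and either $\chi(\Lambda z)=0$ or $|\eta|\ge\Lambda d\to\infty$.

**The last rest.** Now $h=d$. Since $g$ is uniformly continuous and $\Lambda d\to\infty$, (19) gives

$$g_d*r_m=\frac{(-ic/2)^m}{\Lambda d}\Big[\chi(\Lambda z)\,g\Big(\frac{Y-Y_n}d\Big)+o(1)\Big],\qquad g_d*|r_m|\le\frac C{\Lambda d}.$$

On the slab $|Y-Y_{n+1}|\le d/2$ we have $Y-Y_n\ge d/2$. There $r_m=O((\Lambda d)^{-2})=o(d^3/\Lambda)$. Integrate $\rho_t=-v+O(W_m/G)$ over $I_m$, and use (18) and (12). At the end of $I_m$, on the slab,

$$\rho_{(1,0)}=a_n\Big[\chi(\Lambda z)\frac{g((Y-Y_n)/d)}{g(1)}+o(1)\Big].\tag{20}$$

Thus viscosity has carried the wave out of the old strip, and the background stratification has recorded it in the temperature.

**Later times.** On the slab $\mathcal CV=0$, by (9). The last fast move therefore changes $\rho_{(1,0)}$ by

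$$O(\Lambda^2G^{-2}W_{m+1})=O(\Lambda^{8m+8}G^{-1}a_n)=o(a_n).$$

After that move, (17) gives

$$|\partial_t\rho_{(1,0)}|\le CM^{-1/2}W\le M^{-1/4}a_n.\tag{21}$$

Hence (20) holds until time $T$.

### 3.6. Verification of the conclusions

**Property $(\mathrm P_n)$.** By (16), only the modes $(j,0)$ are present on $\Sigma_n$. The new amplitudes are $(Q_j,P_j)=(\psi_{(j,0)},\rho_{(j,0)})$, with $Q_0=0$.

For $j\ne0$ we have $|\kappa_{(j,0)}|\ge N\delta_n/2$ on $\Sigma_n$. Hence $Q_j=\mathcal O(\Theta^4N^{-4})$.

For $|j|\ne1$ we have $|P_j|\le C\Lambda^2M^{-1/4}W=o(a_n)$. Together with (20), this gives $|P_j|\le Ca_n$ for all $j$. Also $P_j=\mathcal O(\Theta a_n)$.

In the variables $(\Theta t,\Lambda X,\Lambda Y)$, the set $\Sigma_n$ is a product of intervals of length at least one. By interpolation, a derivative of $P_j$ of order $i$ in these variables is at most $C_Ra_n\Theta^{i/R}$, for any $R>i$. Take $R$ large in terms of $k$. The bound is then at most $a_n\Lambda^{1/12}$ for $i\le(k+1)^{16}$.

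Since $\Theta\le\Theta_{n+1}^{2/3}$ and $\Lambda\le\Lambda_{n+1}^{2/3}$, the derivative bounds in $(\mathrm P_n)$ follow. The condition at $p_{n+1}$ follows from (20) and (21), with new constant $1+o(1)$.

**(c).** On the segment, $\rho_n=2a_n\cos(Nz)+o(a_n)$.

**(a).** First keep the replacements of §3.1. Lemma 2 gives

$$\|E_{1,0}\|_{C^k}\le C\Theta^{k+C}/N=o(N^{-1/2}).$$

By (13) and (15), all other terms of the residual, including the seed, are $O(N^{k+2-k^2})$ in $C^k$.

The residual involves at most four derivatives of $U_n$ and three of $U_{n-1}$. Restoring the old layer changes it by $O(N^{2k+8-k^3/4})$ in $C^k$. Restoring $\sigma$ changes its first component by $O(N^{2k+8-k^2/4})$. The second component does not involve $\sigma$. This proves (a).

**(b).** Use $\psi\preceq N^{-2}$, $\rho\preceq N^{-1}$, and

$$\psi_\mu\preceq\frac1{N|\xi_\mu|(1+\kappa_\mu^2)}.$$

The derivatives $\nabla$, $D$ and $\partial_Y|_z$ of the phase are bounded by $2|\xi_\mu|$, $|\kappa_\mu|$ and $CM$, respectively. For $t\ge t_{n+1}$, use (6) as well. Restoring $\sigma$ in $D$ is harmless, as in (a). Constants depending on $k$ are absorbed in one more factor $\Theta$.

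This proves the Proposition. ∎

## 4. Proof of the Theorem

**The layers.** Enlarge $n_*(k)$ so that it is a strictly increasing sequence of integers, and so that $n\ge n_*(k)$ implies $n\ge J(k)^5$ and $N_n^{k^{-13}}\ge e^{n^5}$. We also take it large enough to absorb the constants depending on $k$ below. For large $n_0$, the sequence $k_n=\max\{k:n_*(k)\le n\}$ is admissible.

For $n=n_0$, set $\psi_n=0$ and

$$\rho_n=2a_nH\Big(\frac{t-t_n}{d_n^2}\Big)\chi(\Lambda_nz_n)\,\chi\Big(\frac{Y-Y_{n+1}}{d_n}\Big)\cos(N_nz_n).$$

This pair has property $(\mathrm P_{n_0})$ with $c=1$. Put $(f_{n_0},h_{n_0})=E(U_{n_0})$. The Proposition produces all later layers.

The sum $(\psi,\rho)=\sum U_n$ is locally finite on $[0,T)$. Since $E$ is quadratic, (3) gives

$$E(\psi,\rho)=\sum_n(f_n,h_n).$$

**Removing the heat source.** Let $e_n$ solve

$$\partial_te_n+\{\psi,e_n\}=-h_n,\qquad e_n(0)=0.$$

Write $N=N_n$ and $k=k_n$. Within distance $1/\Lambda_n$ of $S_n$, only $\psi_{n-1},\psi_n,\psi_{n+1}$ are present. By (b), their total speed is at most $N^{-1/4}<1/\Lambda_n$. So trajectories that meet $S_n$ stay in this neighbourhood, and $e_n$ is smooth on $[0,T]\times\mathbb R^2$.

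Use the coordinates $(z_n,Y)$ on $[t_n,t_{n+1}]$, and $(z_{n+1},Y)$ afterwards. In both cases, (b) gives on this neighbourhood

$$|\psi_{zz}|\le N^{1/4},\qquad|\psi_{zY}|+|\psi_{YY}|\le N^{-1/4}.$$

On each of the two intervals, the linearized flow is therefore bounded in the norm $N^{1/4}|\delta z|+|\delta Y|$. Along these trajectories, the flow map $\Phi$ between any two times in $[t_n,T]$ satisfies $|\nabla\Phi|\le N$.

Derivatives of the velocity of order $i\le k$ are at most $CN^{2i}$. Differentiating the flow equation and using variation of constants gives, inductively, $|\nabla^i\Phi|\le C_iN^{6i-5}$.

Now integrate $h_n$ along trajectories, and use the equation for $e_n$ to estimate time derivatives. With an absolute exponent $C$, part (a) yields

$$\|e_n\|_{C^k}\le C_kN^{Ck}\|h_n\|_{C^k}\le N^{-1}\qquad(n>n_0),$$

because $k\ge k_0$. As $k_n\to\infty$, both $e=\sum e_n$ and $\sum f_n$ converge in $C^\infty([0,T]\times\mathbb R^2)$. Moreover,

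$$E_2(\psi,\rho+e)=0,\qquad E_1(\psi,\rho+e)=\sum_nf_n-\partial_Xe.\tag{22}$$

**The solution and the force.** Let $\chi_b\in C_c^\infty(\mathbb R^2)$ equal one on a disc about the origin on which $\theta_0=y$. Put $u_b=\nabla^\perp(-\frac12\sigma'y^2\chi_b)$, and let $\theta_b$ be the transport of $\theta_0$ by $u_b$. Both are smooth on $[0,T]$.

For large $n_0$, the function $\sigma$ is uniformly small. Then $u_b=(\sigma'y,0)$ and $\theta_b=y$ on the concentric disc of half the radius. This smaller disc contains the supports of $\psi$, $\rho$ and $e$. In the original coordinates, set

$$u=u_b+\nabla^\perp\psi,\qquad\theta=\theta_b+\rho+e .$$

These have the required initial data. By (22), $\theta$ is exactly transported by $u$, and

$$Z=\operatorname{curl}(\partial_tu+u\cdot\nabla u-\partial_y^2u-\theta e_2)$$

extends to an element of $C_c^\infty([0,T]\times\mathbb R^2)$. It has spatial mean zero, being the curl of a compactly supported field for $t<T$. With $\bar Z=\int Z\,dx$, put

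$$f=\Big(-\chi(x)\int_{-\infty}^y\bar Z\,dy',\ \int_{-\infty}^x\big(Z-\chi(x')\bar Z\big)\,dx'\Big).$$

Then $f\in C_c^\infty([0,T]\times\mathbb R^2)$ and $\operatorname{curl}f=Z$. What remains in the momentum equation is curl-free and supported in a fixed disc. It is therefore the gradient of a pressure supported in that disc, and (1) holds.

**Bounds and blow-up.** Summing (b) shows that $\partial_yu$ and $\partial_y^2u$ are bounded. The spatial $C^s$ norms of $\nabla\psi_n$ and $\rho_n$ are at most $C\Theta_n^{C_0}N_n^{s-1}$. These are summable for $s<1$.

Let $n$ be large and $t\ge t_{n+1}$, and consider the segment in (c). By (2) and (3), the only other layer that can meet it is $U_{n+1}$, and $|\rho_{n+1}|=o(a_n)$. On this segment $\theta_b$ is constant, and $e$ varies by $O(1/N_n)=o(a_n)$. Therefore

$$\|\partial_x\theta(t)\|_\infty\ge\frac{a_nN_n}{2\pi}\ge G_{n+1}\ge e^{(n+1)^5}.$$

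For $t\le t_{n+2}$ we have $T-t\ge e^{-2(n+2)^3}$. This proves the stated growth of $\nabla\theta$.

Finally, the transport equation gives

$$\|\nabla\theta(t)\|_\infty\le\|\nabla\theta_0\|_\infty\exp\int_0^t\|\nabla u\|_\infty\,dt'.$$

Incompressibility gives $|\nabla u|\le|\operatorname{curl}u|+C|\partial_yu|$. Since $\partial_yu$ is bounded, $\int_0^T\|\operatorname{curl}u\|_\infty\,dt=\infty$. ∎
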